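# Realizing bubble trees for the planar Lane–Emden and Hénon problems in arbitrary domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nondegenerate balanced bubble tree is realized, for large $p$, by solutions of $-\Delta u=|x|^\alpha|u|^{p-1}u$ in every smooth bounded planar domain. No symmetry or genericity of the domain is required. This proves the conjectures of Pistoia–Ricciardi on towers and of Battaglia–Ianni–Pistoia on clusters, and gives their Hénon analogues. It disproves the conjecture of Wang–Wei–Wu–Zhao that singular limit bubbles have only one singular point. It also shows that every finite nesting pattern of closed curves occurs in a nodal set. Finally, we construct the borderline cluster with $k=3$ in the disc.

## 1. Introduction

Let $\Omega\subset\mathbb R^2=\mathbb C$ be a smooth bounded domain and let $\alpha\ge0$. We study, as $p\to\infty$,
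$$-\Delta u=|x|^\alpha|u|^{p-1}u\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega. \tag{1.1}$$

### Previous results

For $\alpha=0$, Esposito, Musso and Pistoia [EMP] constructed solutions with simple isolated peaks in general domains. Sign-changing solutions can also concentrate several bubbles at one point.

- **Towers** of concentric bubbles were found for $\alpha=0$ in the disc [GGP, IS] and in domains with rotational symmetry [DIP]. Pistoia and Ricciardi [PR] constructed towers of any height when $\Omega=-\Omega$.
- **Clusters** consist of a positive bubble surrounded by a collapsing regular $k$-gon of negative bubbles. In domains with dihedral symmetry they were constructed by Battaglia, Ianni and Pistoia [BIP] for $\alpha=0$ and $k=4,5$, and by Gladiali and Yang [GY] for $\alpha>0$.
- Wang, Wei, Wu and Zhao [WWWZ] proved, for $\alpha=0$, that bounded-energy sequences form a finite **bubble tree** at each interior concentration point. They derived necessary conditions on the tree and showed that symmetric clusters require $3\le k\le5$.

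To my knowledge, every previous construction with several bubbles at one point uses a symmetry of $\Omega$. These papers leave four problems open.

1. Do towers exist without symmetry? This is conjectured in [PR, Remark 1.2] and asked in [GY, §1].
2. Do clusters exist without symmetry? This is conjectured in [BIP, Remark 1.6] and asked in [GY, §1].
3. Does every singular limit bubble of the Dirichlet problem have exactly one singular point? This is conjectured in [WWWZ, Remark 1.7].
4. Does the cluster with $k=3$ exist? See [BIP, Remark 1.4] and [WWWZ, Remark 1.12].

### New results

The main result is a general existence theorem for bubble trees, Theorem 3 below. We first state its consequences. Write the Dirichlet Green function as $G(x,x')=-\log|x-x'|+H(x,x')$, and put
$$\mathcal R(\xi)=2H(\xi,\xi)+\alpha\log|\xi|.$$
This is defined on $\Omega'=\Omega$ if $\alpha=0$, and on $\Omega'=\Omega\setminus\{0\}$ if $\alpha>0$. It tends to $-\infty$ at $\partial\Omega'$. Define $\tau_1=1$ and $\tau_{j+1}>1$ by
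$$(\tau_{j+1}-1)e^{-1/(\tau_{j+1}-1)}=(\tau_j+1)e^{1/(\tau_j+1)}. \tag{1.2}$$
Direct evaluation gives $5.18<\tau_2<5.2$.

**Theorem 1.** *Let $\Omega$ and $\alpha\geq 0$ be arbitrary. For each configuration below and all sufficiently large $p$, problem (1.1) has a solution of that type, with $p\int|\nabla u_p|^2$ bounded.*

(a) *A tower of any number $m$ of bubbles with alternating signs. Its nodal set consists of exactly $m-1$ nested Jordan curves.*

(b) *A cluster with $k=4$ or $k=5$. Its nodal set is one Jordan curve.*

(c) *Two negative regular bubbles and a positive bubble with exactly two singular points.*

(d) *A solution whose nodal set is a finite union of disjoint Jordan curves, some of which form any prescribed finite nesting pattern.*

*In (a)–(d) the concentration point can be made to approach the set of maxima of $\mathcal R$, or any prescribed nondegenerate critical point of $\mathcal R$.*

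(e) *Let $\alpha>0$ and $0\in\Omega$. Towers as in (a) exist at the origin if $\frac{2+\alpha}2\tau_j\notin\mathbb N$ for $1\le j\le m$. If $\alpha\notin2\mathbb N$, clusters whose nodal set is one Jordan curve exist at the origin for every integer $k$ with*
$$\tfrac{3(2+\alpha)}2<k<\tfrac{2+\alpha}2\tau_2 .$$

The range of $k$ in (e) is exactly that of [GY].

**Theorem 2.** *Let $\Omega$ be the unit disc and $\alpha=0$. For large $p$ there is a solution consisting of a positive regular bubble at $0$ and three negative regular bubbles at $\varrho_pe^{2\pi ij/3}$. The bubbles have scale $e^{-(1/4+o(1))p}$, while $\varrho_p\to0$ and $p^{-1}\log\varrho_p\to0$.*

Thus problems 1, 2 and 4 have positive answers, and problem 3 has a negative answer. We do not treat concentration at the origin for the discrete sets of $\alpha$ excluded in (e), or $k=3$ in general domains.

The proof uses no higher-order ansatz. With the rescaled densities as unknowns, (1.1) becomes a regular perturbation of a triangular limit system. A conservation law removes the translation obstructions, and a variational argument on a torus removes the rotation obstructions. Solving modulo a cokernel and then balancing fluxes is a standard idea in geometric gluing [K]. The variational step is of the usual Lyapunov–Schmidt type, as in [EMP].

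## 2. Balanced trees and the main theorem

For $0<\gamma<1$, let $\mathcal B_\gamma$ be the space of $f\in L^\infty(\mathbb C)$ with $\|f\|=\operatorname{ess\,sup}\langle y\rangle^{2+\gamma}|f|<\infty$, where $\langle y\rangle=2+|y|$. Put
$$M(f)=\frac1{2\pi}\int f,\qquad Nf(y)=-\frac1{2\pi}\int\log|y-y'|\,f(y')\,dy'.$$
Standard potential estimates give $|Nf(0)|+\|\nabla Nf\|_{C^{0,1/2}}\le C\|f\|$ and, for $|y|\ge1$,
$$\big|Nf+M(f)\log|y|\big|+|y|\,\big|\nabla(Nf+M(f)\log|y|)\big|\le C\|f\|\,|y|^{-\gamma}. \tag{2.1}$$

Let $T$ be a finite tree with root $r$. The parent of $v$ is $v^-$, and $r$ has a formal parent $o\notin T$. We write $v'\preceq v$ if $v'$ is $v$ or a descendant of $v$. Sums over $c$ run over the children of $v$.

Either all vertices are *free*, or the vertices on one path from $r$ to a leaf are *pinned* and the others are free. The second option is allowed only if $\alpha>0$ and $0\in\Omega$. Put $\alpha_v=\alpha$ for pinned $v$, $\alpha_v=0$ for free $v$, and $\beta_v=2+\alpha_v$.

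**Definition.** A *balanced tree* assigns the following data to each $v\in T$.

- A sign $\sigma_v\in\{0,\pm1\}$ and a level $a_v$. At a *bubble vertex*, $a_v=\sigma_v=\pm1$. At a *vortex vertex*, $\sigma_v=0$, $|a_v|<1$, and there are at least two children. We set $a_o=\sigma_o=0$.
- Distinct points $y_c\in\mathbb C$ for the children, with $y_c=0$ if $c$ is pinned.
- A real charge $Q_v$, a density $f_v\in\mathcal B_\gamma$ for some $\gamma$, and a constant $h_v$, which is zero at vortex vertices.

With
$$w_v=h_v+Nf_v-\sum_cQ_c\log|y-y_c|,\qquad P_v=M(f_v)+\sum_cQ_c,$$
we require
$$f_v=\sigma_v|y|^{\alpha_v}e^{\sigma_vw_v}, \tag{T1}$$
$$F_c:=\nabla\big(w_v+Q_c\log|y-y_c|\big)(y_c)+\frac{\alpha_vQ_c}4\frac{y_c}{|y_c|^2}=0\quad\text{for free children }c, \tag{T2}$$
$$\beta_v<|P_v|<|Q_v|,\qquad P_ve^{\beta_va_v/P_v}=Q_ve^{\beta_va_{v^-}/Q_v}. \tag{T3}$$
Here and below, terms with a factor $\alpha$ or $\alpha_v$ are omitted when that factor is zero.

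Thus each vertex carries either a Liouville bubble, possibly singular, or a stationary configuration of point vortices.

Starting from $A_o=1$ and $t_o=b_o=0$, define heights $A_v$, depths $t_v$, neck lengths $l_v$, fluxes $q_v$ and values $b_v$ by
$$\frac{A_v}{A_{v^-}}=\frac{Q_v}{P_v}=e^{\beta_vl_v},\quad t_v=t_{v^-}+l_v,\quad q_v=P_vA_v=Q_vA_{v^-},\quad b_v=a_vA_v. \tag{2.2}$$
Then $l_v>0$, and
$$q_v=\sum_{v'\preceq v}A_{v'}M(f_{v'}),\qquad b_v=b_{v^-}+q_vl_v. \tag{2.3}$$
The last identity is equivalent to the equation in (T3).

**Nondegeneracy.** At $v$, consider variations $(\dot f_v,\dot h_v,\dot y_c,\dot a_v)$ with $\dot f_v$ in some $\mathcal B_\gamma$. We require $\dot a_v=0$ at a bubble vertex, $\dot h_v=0$ at a vortex vertex, and $\dot y_c=0$ for pinned $c$. The charges vary according to
$$(1-\beta_ca_v/Q_c)\,\dot Q_c+\beta_c\dot a_v=0. \tag{2.4}$$
The coefficient of $\dot Q_c$ is positive.

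A variation is *trivial* if $\dot a_v=0$ and it is generated by a similarity field $V(y)=\mu_1y+\mu_0$, where $\mu_i\in\mathbb C$ and $\mu_0=0$ for pinned $v$. This means that $\dot y_c=V(y_c)$ and, at a bubble vertex,
$$\dot w_v=-V\cdot\nabla w_v-\sigma_v\beta_v\operatorname{Re}\mu_1.$$
The tree is *nondegenerate* if, at each vertex, every variation solving the linearizations of (T1) and (T2) is trivial.

**Theorem 3.** *Let $T$ be a nondegenerate balanced tree. For all large $p$ there are a solution $u_p$ of (1.1), points $x_v$, complex scales $d_v$, and numbers $b_{v,p}\to b_v$ with the following properties.*

(i) *We have $-p^{-1}\log|d_v|\to t_v$ and $(x_c-x_v)/d_v\to y_c$. With $x=x_v+d_vy$,*
$$p\big(u_p(x)-b_{v,p}\big)\to A_vw_v(y),\qquad p|d_v|^2|x|^\alpha|u_p(x)|^{p-1}\to|f_v(y)|,$$
*locally uniformly in $\mathbb C\setminus\{y_c\}$.*

(ii) *These bubbles carry all the mass and energy:*
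$$p\int_\Omega|x|^\alpha|u_p|^{p-1}\to\sum_v\int|f_v|,\qquad p\int_\Omega|\nabla u_p|^2\to\sum_vA_v^2\int|f_v|.$$

(iii) *If $r$ is pinned, then $x_r=0$. Otherwise $x_r$ can be made to approach the set of maxima of $\mathcal R$, or any prescribed nondegenerate critical point of $\mathcal R$.*

(iv) *Suppose $a_v\ne0$ for all $v\in T$. Then the nodal set consists of disjoint Jordan curves $C_v\subset\Omega$, one for each $v$ with $a_va_{v^-}<0$. The curve $C_{v'}$ lies inside $C_v$ exactly when $v'\prec v$.*

## 3. Solving the equation up to multipliers

Put $\varepsilon=1/(p-1)$, $g(s)=|s|^{p-1}s$ and $u=\varepsilon^\varepsilon U$. Then (1.1) becomes $-\Delta U=\varepsilon|x|^\alpha g(U)$.

### 3.1. Constants

The function $s\mapsto(a_v-P_vs)e^{\beta_vs}$ goes from $a_v$ to $a_{v^-}$ on $[0,l_v]$. Its derivative is $(\beta_va_v-P_v-\beta_vP_vs)e^{\beta_vs}$, which has the strict sign of $-P_v$. Hence its modulus is less than $1$ on $(0,l_v)$. Moreover,
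$$\sigma_vQ_c<-2\quad\text{for every child $c$ of a bubble vertex }v. \tag{3.1}$$

Fix $\kappa>0$ small in terms of the tree, with $4\kappa<\min l_v$. Then choose $\gamma>0$ so small that
$$|a_v-P_vs|\,e^{(\beta_v+4\gamma)s}\le1\qquad(0\le s\le l_v-\kappa/2), \tag{3.2}$$
with strict inequality at vortex vertices. Put $\mathcal B=\mathcal B_\gamma$ and $\eta=e^{-\kappa/\varepsilon}$. We write $O_*$ for any quantity bounded by $Ce^{-c_0/\varepsilon}$ with $c_0>0$, uniformly in all parameters.

Let $\mathfrak k_v$ be the real span of the vector fields $1,i,iy$ if $v$ is free, and of $iy$ if $v$ is pinned. Let $n_v$ be the dimension of $\{V\cdot\nabla w_v:V\in\mathfrak k_v\}$. These functions tend to zero at infinity, so none is a nonzero constant. We can therefore choose
$$Z_v\in C_c^\infty(\mathbb C\setminus\{y_c\};\mathbb R^{n_v}),\qquad\int Z_v=0,$$
whose components are dual to a basis of this space.

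The space $\mathcal S_v$ of trivial variations has dimension $n_v+1$. At a bubble vertex this follows from $\dot w_v(\infty)=(P_v-\sigma_v\beta_v)\operatorname{Re}\mu_1$ and $|P_v|>\beta_v$. At a vortex vertex it follows because $V$ is determined by its values at two of the poles $y_c$.

### 3.2. Unknowns

From now on a superscript $0$ denotes the data of the given tree. The unknown $X$ consists of:

- $f_v\in\mathcal B$ for $v\in T\cup\{o\}$;
- $t_v\in\mathbb R$ and $\lambda_v\in\mathbb R^{n_v}$ for $v\in T$;
- $h_v\in\mathbb R$ for bubble vertices;
- $y_c\in\mathbb C$ for free $c\ne r$.

The base point $X^0$ has $f_o=0$ and $\lambda=0$. For each $v\in T$, we restrict the deviation of $(f_v,h_v,(y_c))$ from its base value to a closed complement of $\mathcal S_v$. We work in a ball of small fixed radius $\delta$ about $X^0$.

Define $l_v=t_v-t_{v^-}$ and $A_v=A_{v^-}e^{\beta_vl_v}$. Define $q_v,b_v$ by (2.3), and then $P_v,Q_v,a_v$ by (2.2). Put
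$$\tilde f_v=f_v+\lambda_v\cdot Z_v,\qquad \tilde f_o=f_o,\qquad w_v=h_v+N\tilde f_v-\sum_cQ_c\log|y-y_c|.$$

The parameters are angles $\theta\in\mathbb T=(\mathbb R/2\pi\mathbb Z)^T$ and a point $\xi\in K$. Here $K=\{0\}$ if $r$ is pinned. Otherwise $K\subset\Omega'$ is the compact closure of a Lipschitz domain. Set $y_r=\xi$, $x_o=0$, $d_o=1$, and
$$x_v=x_{v^-}+d_{v^-}y_v,\qquad d_v=k_v^{-\alpha/2}e^{-t_v/\varepsilon+i\theta_v}.$$
Here $k_v=1$ if $v$ is pinned or $\alpha=0$. Otherwise $k_v=|y_{\hat v}|$, where $\hat v$ is the first free vertex on the path from $r$ to $v$.

Let $U$ solve
$$-\Delta U=\varepsilon\sum_{v\in T\cup\{o\}}\frac{A_v}{|d_v|^2}\,\tilde f_v\Big(\frac{x-x_v}{d_v}\Big)\ \text{ in }\Omega,\qquad U=0\ \text{ on }\partial\Omega. \tag{3.3}$$

Fix a smooth radial cutoff $0\le\zeta\le1$, equal to $1$ on $B_1$ and supported in $B_2$. Put
$$\chi^v(x)=\zeta\Big(\frac{x-x_v}{\eta|d_{v^-}|}\Big),\qquad\chi^o=1_\Omega,\qquad\chi_v=\chi^v-\sum_c\chi^c.$$
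The $\chi_v$ form a partition of unity on $\Omega$. In the coordinate $y=(x-x_v)/d_v$, the function $\chi_v$ vanishes outside
$$\Omega_v=\{|y|\le2\eta|d_{v^-}/d_v|,\ \ |y-y_c|\ge\eta\text{ for all }c\},\qquad\Omega_o=\Omega\setminus B_\eta(\xi).$$
On $\Omega_v$ put
$$\ell(y)=\min(1,\min_c|y-y_c|),\qquad\omega_v(y)=|d_v|^2A_v^{p-1}|x_v+d_vy|^\alpha.$$
Let $D$ denote differentiation in $(X,\xi,\theta)$ at fixed $y$.

**Lemma 4.** *For $v\in T$ and $y\in\Omega_v$,*
$$U(x_v+d_vy)=b_v+\varepsilon B_v+\varepsilon A_vW_v(y),\qquad W_v=w_v+\rho_v. \tag{3.4}$$
*Here $B_v=B_v(X,\xi)$ is bounded in $C^1$ and independent of $y,\varepsilon,\theta$. On $\Omega_o$,*
$$U=\varepsilon\big(q_rG(\cdot,\xi)+N_\Omega f_o+\rho_o\big), \tag{3.5}$$
*where $N_\Omega$ is the inverse of the Dirichlet operator $-\Delta$. In all cases $|\rho_v|+\ell|D\rho_v|=O_*$.*

*Moreover, $\omega_v=|y|^\alpha$ for pinned $v$, and $|\omega_v-1|+|D\omega_v|=O_*$ for free $v$.*

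*Proof.* The function $U/\varepsilon$ equals
$$\Psi(x)=\sum_{v'}A_{v'}\Big[N\tilde f_{v'}\Big(\frac{x-x_{v'}}{d_{v'}}\Big)-M(f_{v'})\log|d_{v'}|\Big]$$
minus the harmonic extension of $\Psi|_{\partial\Omega}$. We have $D\log d_v=O(1/\varepsilon)$ and $|d_v/d_{v^-}|\le\eta^3$. Call an error admissible if it satisfies the bound claimed for $\rho_v$.

Let $c$ be a child of $v$, let $v'\preceq c$, and let $|y-y_c|\ge\eta$. Then
$$y'=\frac{x-x_{v'}}{d_{v'}}=\frac{d_v}{d_{v'}}\big(y-y_c+O(\eta^3)\big)$$
is exponentially large, and $Dy'/y'=O(\varepsilon^{-1}+|y-y_c|^{-1})$. By (2.1), the $v'$-term of $\Psi$ is, up to an admissible error,
$$-A_{v'}M(f_{v'})\big(\log|d_v|+\log|y-y_c|\big). \tag{3.6}$$
Taking $v=o$ and using the maximum principle gives (3.5).

Now let $v\preceq c$, where $c$ is a child of $m\in T\cup\{o\}$. On $\Omega_v$ we have $(x-x_m)/d_m=y_c+O(\eta)$, and the $D$-derivative of the error is $O(\eta/\varepsilon)$. Since $N\tilde f_m\in C^{1,1/2}$, the $m$-term is
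$$A_m\big[N\tilde f_m(y_c)-M(f_m)\log|d_m|\big]$$
up to an admissible error. If $v'\preceq c'$ for another child $c'$ of $m$, then (3.6) at $m$ gives the constant $-A_{v'}M(f_{v'})(\log|d_m|+\log|y_c-y_{c'}|)$. By interior estimates, the harmonic correction is $q_rH(\xi,\xi)+(N_\Omega f_o-Nf_o)(\xi)$ up to an admissible error.

Adding these terms, the nonconstant part is $A_v(w_v-h_v)$. The coefficient of $1/\varepsilon$ is
$$\sum_{v'\in T}A_{v'}M(f_{v'})\,t_{v\wedge v'}=\sum_{m\in T,\ v\preceq m}q_ml_m=b_v,$$
where $v\wedge v'$ is the last common ancestor. The remaining constants form $B_v$.

For pinned $v$ we have $x_v=0$ and $A_v=e^{(2+\alpha)t_v}$. For free $v$, with $m=\hat v^-$, we have $A_v=e^{2t_v+\alpha t_m}$ and $|x|=e^{-t_m/\varepsilon}|y_{\hat v}+O(\eta)|$. The statements about $\omega_v$ follow. ∎

### 3.3. The equations

For a function $w$, a function $\psi$ and a holomorphic vector field $V$, put
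$$S(w,\psi;V)=(V\cdot\nabla w)\nabla w-\tfrac12|\nabla w|^2V+\psi V.$$
Then
$$\operatorname{div}S=(V\cdot\nabla w)\Delta w+\operatorname{div}(\psi V). \tag{3.7}$$
For free $c$ and $z\in\mathbb C$, define near $x_c$ the field $V_{c,z}(x)=z(x/x_c)^{-\alpha/2}$, with $V_{c,z}=z$ if $\alpha=0$. It is holomorphic and satisfies $\operatorname{div}(|x|^\alpha V_{c,z})=0$.

Fix $r_0>0$ so that, at each $v$, the discs $B_{4r_0}(y_c^0)$ are disjoint and miss $\operatorname{supp}Z_v$. Take $\delta\ll r_0$. Put $\zeta_c(y)=\zeta((y-y_c^0)/r_0)$, and let $\jmath$ be a radial mollifier supported in $B_{r_0/4}$.

On $\Omega_v$ set $u_v=\sigma_v+\varepsilon W_v$ at bubble vertices. At vortex vertices and at $o$, set $u_v=U(x_v+d_vy)/A_v$. Consider the system
$$f_v=\chi_v\omega_vg(u_v)\qquad(v\in T\cup\{o\}), \tag{E1}$$
$$a_v+\varepsilon B_v/A_v=\sigma_v\qquad(v\text{ a bubble vertex}), \tag{E2}$$
$$\int S\Big(w_v+\jmath*\rho_v,\ \frac{\omega_v|u_v|^{p+1}}{1+2\varepsilon};\ V_{c,z}(x_v+d_vy)\Big)\cdot\nabla\zeta_c\,dy=0. \tag{E3}$$
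Equation (E3) is imposed for $z=1,i$ and every free child $c$ of every $v\in T$. Write the system as $\Phi_\varepsilon(X;\xi,\theta)=0$.

The limit system $\Phi_0(X)=0$ consists of $f_o=0$, the equations $a_v=\sigma_v$ at bubble vertices,
$$\mathcal D_v:=f_v-\sigma_v|y|^{\alpha_v}e^{\sigma_vw_v}=0,$$
and
$$\int S\big(w_v,\ |\sigma_v||y|^{\alpha_v}e^{\sigma_vw_v};\ z(y/y_c)^{-\alpha_v/2}\big)\cdot\nabla\zeta_c=0. \tag{3.8}$$

**Lemma 5.** *If $\delta$ is small, then $\Phi_\varepsilon\to\Phi_0$ in $C^1$ on the $\delta$-ball, uniformly in $(\xi,\theta)$. Moreover, $\partial_\xi\Phi_\varepsilon=O(\varepsilon)$ and $\partial_\theta\Phi_\varepsilon=O_*$.*

*Proof.* For fixed $\varepsilon$ the map is $C^1$, because the cutoffs have bounded supports and $N$ maps into $C^{1,1/2}_{\rm loc}$. We claim that on $\Omega_v$
$$|u_v|\le C,\qquad\omega_v|u_v|^{p-1}\le C\ell^2\langle y\rangle^{-2-3\gamma}, \tag{3.9}$$
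with an extra factor $O_*$ in the second bound when $\sigma_v=0$. Fix a large radius $R_0$.

Suppose $|y|\ge R_0$. Then $s=\varepsilon\log|y|$ lies in $[0,l_v^0-\kappa/2]$. At a bubble vertex, $u_v=a_v^0-P_v^0s+O(\delta s+\varepsilon)$. For small $\delta$, (3.2) gives
$$|u_v|\le(1+C\varepsilon)e^{-(\beta_v+3\gamma)s}.$$
Raising this to the power $p-1=1/\varepsilon$ proves (3.9). At a vortex vertex the error is $O(\delta+\varepsilon)$. The strict inequality in (3.2) absorbs it and gives the extra factor.

Suppose $|y|\le R_0$. At a bubble vertex, $|\varepsilon W_v|\le C\kappa<1$, so $0<\sigma_vu_v\le e^{\varepsilon\sigma_vW_v}$. By (3.1), $|u_v|^{p-1}\le e^{\sigma_vW_v}\le C\ell^2$. If $\sigma_v=0$, then $|u_v|\le|a_v^0|+C\kappa+O(\delta)\le e^{-3\kappa}$, so $|u_v|^{p-1}\le\eta^3\le\eta\ell^2$. This proves (3.9).

Next, $|DW_v|+|D\chi_v|\le C(\ell^{-1}+\log\langle y\rangle)$. At a bubble vertex, $Dg(u_v)=(1+\varepsilon)|u_v|^{p-1}DW_v$. Hence the right side of (E1) and its $D$-derivative are bounded by $C\ell\langle y\rangle^{-2-2\gamma}$. The same holds for their limits. They converge uniformly where $|y|$ and $1/\ell$ are bounded, so they converge in $\mathcal B$.

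Their dependence on $(\xi,\theta)$ is through $\rho_v$, $\omega_v$ and the outer cutoff. The outer cutoff varies only where $|y|$ is exponentially large. Thus these derivatives are $O_*$ in $\mathcal B$.

When $\sigma_v=0$, the right side of (E1) and its derivative are $O_*$ in $\mathcal B$. The assertions for (E2) and (E3) follow from Lemma 4 and the same bounds, since (E3) is an integral over a fixed annulus. ∎

**Lemma 6.** *We have $\Phi_0(X^0)=0$, and $D_X\Phi_0(X^0)$ is invertible.*

*Proof.* Apply (3.7) outside a small disc about $y_c$ and let its radius tend to zero. With $V=z(y/y_c)^{-\alpha_v/2}$, the left side of (3.8) equals
$$2\pi Q_c\,z\cdot F_c+\int\zeta_c\,\mathcal D_v\,V\cdot\nabla w_v. \tag{3.10}$$
The second term of $F_c$ comes from the self-interaction $-\frac\pi2Q_c^2\operatorname{div}V(y_c)$. In particular $\Phi_0(X^0)=0$.

The map $f\mapsto f_v^0Nf$ is compact on $\mathcal B$, so the derivative is Fredholm. The scalar unknowns outnumber the scalar equations by $\sum(n_v+1)$. This is exactly the codimension imposed in §3.2, so the index is zero. Let $\dot X$ lie in the kernel.

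Both $\mathcal D_v$ and $\lambda_v$ vanish at $X^0$. Also $\langle y\rangle\nabla w_v$ depends continuously on $X$ in $L^1(\langle y\rangle^{-2-\gamma}dy)$. This justifies differentiating (3.10), and the identity below, at $X^0$. We obtain $\dot f_o=0$, $\dot{\mathcal D}_v=0$ and $\dot F_c=0$.

For $V\in\mathfrak k_v$ we have $(V(y)-V(y'))\cdot(y-y')=0$. Therefore the mutual logarithmic forces among $\tilde f_v$ and the point charges cancel when tested against $V$. In addition, $\sigma_v|y|^{\alpha_v}e^{\sigma_vw_v}V\cdot\nabla w_v$ is a divergence with integral zero. Hence, for every $X$,
$$\int(\mathcal D_v+\lambda_v\cdot Z_v)\,V\cdot\nabla w_v+2\pi\sum_{c\text{ free}}Q_cV(y_c)\cdot F_c=0.$$
Differentiating and using the choice of $Z_v$ gives $\dot\lambda_v=0$.

By (2.2) and (2.3), for every $X$,
$$\mathcal K_v:=\log|P_v|+\beta_va_v/P_v=\log|Q_v|+\beta_va_{v^-}/Q_v.$$
We show $\dot{\mathcal K}_v=0$ by induction from the leaves. If this holds for the children of $v$, then (2.4) holds. Nondegeneracy gives $\dot a_v=0$ and $(\dot f_v,\dot h_v,\dot y_c)\in\mathcal S_v$. This variation also lies in the chosen complement, so it vanishes. Then $\dot Q_c=0$ and $\dot P_v=0$, so $\dot{\mathcal K}_v=0$.

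At the root, $a_o=0$ gives $\dot Q_r=0$. Finally, $\beta_vl_v=\log(Q_v/P_v)$ gives $\dot t_v=0$ for all $v$. Thus $\dot X=0$. ∎

By Lemmas 5 and 6, the map $X\mapsto X-D_X\Phi_0(X^0)^{-1}\Phi_\varepsilon(X)$ is a contraction of a small fixed ball. We obtain a $C^1$ family of solutions $X_\varepsilon(\xi,\theta)$ with
$$X_\varepsilon\to X^0,\qquad\partial_\xi X_\varepsilon=O(\varepsilon),\qquad\partial_\theta X_\varepsilon=O_*, \tag{3.11}$$
uniformly on $K\times\mathbb T$. By (E2), $u_v=U/A_v$ at every vertex. Hence (3.3) and (E1) give
$$-\Delta U=\varepsilon|x|^\alpha g(U)+\sum_{v\in T}E_v,\qquad E_v=\frac{\varepsilon A_v}{|d_v|^2}\,\lambda_v\cdot Z_v\Big(\frac{x-x_v}{d_v}\Big). \tag{3.12}$$

In the interior of $\{\chi_v=1\}$ all other densities vanish, so $\rho_v$ is harmonic there. In particular, the mollification in (E3) has no effect at the solution. Also $\nabla\rho_v=O_*$ on compact subsets of $\mathbb C\setminus\{y_c^0\}$ for $v\in T$, and $f_o=O_*$.

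## 4. Proof of Theorem 3

We choose $(\xi,\theta)$ so that $\lambda=0$.

### 4.1. Forces

Put $\Lambda_v(V)=\varepsilon^{-2}\int E_v\,V\cdot\nabla U\,dx$. If $V(x)=d_v\hat V(y)$, then
$$\Lambda_v(V)=A_v^2\int(\lambda_v\cdot Z_v)\,\hat V\cdot\nabla W_v\,dy.$$
Since $\nabla W_v\to\nabla w_v^0$ on $\operatorname{supp}Z_v$, the choice of $Z_v$ gives
$$|\lambda_v|\le C|\Lambda_v(i(x-x_v))|+C\max_{|z|=1}|\Lambda_v(d_vz)|. \tag{4.1}$$
The last term is omitted if $v$ is pinned. For free $v$, the same formula gives
$$|\Lambda_v(z)-\Lambda_v(V_{v,z})|\le C\alpha|\lambda_v|\,|z|/|x_v|. \tag{4.2}$$

By (3.7) and (3.12),
$$\operatorname{div}S\Big(U,\frac{\varepsilon|x|^\alpha|U|^{p+1}}{p+1};V_{c,z}\Big)=-\sum_vE_v\,V_{c,z}\cdot\nabla U. \tag{4.3}$$
After rescaling, (E3) therefore says that $\sum_{v\preceq c}\Lambda_v(V_{c,z})=0$. For $v\preceq c$, the fields $V_{v,z}$ and $V_{c,z}$ span the same space as $z$ varies. Subtracting the identities for the children gives
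$$\Lambda_v(V_{v,z})=0\qquad\text{for all free }v\ne r\text{ and all }z\in\mathbb C. \tag{4.4}$$

If $r$ is free, test (4.3) with a cutoff of fixed radius about $\xi$. Using (3.5), (4.4) and the computation behind (3.10), we get
$$\Lambda_r(V_{r,z})=2\pi q_r^2\,z\cdot\Big(\nabla_xH(\xi,\xi)+\frac{\alpha\xi}{4|\xi|^2}\Big)+O_*=\frac\pi2q_r^2\,z\cdot\nabla\mathcal R(\xi)+O_*. \tag{4.5}$$

### 4.2. Critical points of the reduced energy give solutions

The map $(\xi,\theta)\mapsto U$ is $C^1$ into $C(\overline\Omega)$, and hence into $H_0^1(\Omega)$ by (3.12). Define
$$J(\xi,\theta)=\int_\Omega\Big(\frac12|\nabla U|^2-\frac{\varepsilon|x|^\alpha|U|^{p+1}}{p+1}\Big).$$
For any parameter derivative $\partial$, we have $\partial J=\sum\int E_v\,\partial U$. Differentiate (3.4) at fixed $x\in\operatorname{supp}E_v$:
$$\partial U=\text{constant}+\varepsilon\,\partial(A_vW_v)(y)-\big(\partial x_v+(\partial\log d_v)(x-x_v)\big)\cdot\nabla U.$$
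The constant contributes nothing because $\int E_v=0$. By Lemma 4 and (3.11), $\partial(A_vW_v)=o(1)$ at fixed $y$. Thus
$$\varepsilon^{-2}\partial J=-\sum_v\Lambda_v\big(\partial x_v+(\partial\log d_v)(x-x_v)\big)+o(|\lambda|). \tag{4.6}$$

For a $\xi$-derivative, which occurs only when $r$ is free, (3.11) gives $\partial x_v=O(1)$ and $\partial\log d_v=O(1)$. By (4.2) and (4.4),
$$\varepsilon^{-2}z\cdot\nabla_\xi J=-\Lambda_r(V_{r,z})+O(|\lambda|). \tag{4.7}$$

For $\partial=\partial_{\theta_m}$, (3.11) gives $\partial\log d_v=i\delta_{vm}+O_*$. The root and the pinned vertices do not move. For the other vertices, the formula for $x_v$ shows that $\alpha|\partial x_v|/|x_v|$ is $O(1)$ if $v\prec m$, and $O_*$ otherwise. Using (4.2) and (4.4) again,
$$\varepsilon^{-2}\partial_{\theta_m}J=-\Lambda_m(i(x-x_m))+O\Big(\sum_{v\prec m}|\lambda_v|\Big)+o(|\lambda|). \tag{4.8}$$

Suppose $(\xi,\theta)$ is a critical point of $J$. For free $v$ we have $d_v\to0$ and $\alpha|d_v|/|x_v|\to0$. So (4.2), (4.4) and (4.7) give $\Lambda_v(d_vz)=o(|\lambda|)$ for $|z|=1$. Then (4.1) and (4.8) yield
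$$|\lambda_m|\le C\sum_{v\prec m}|\lambda_v|+o(|\lambda|)\qquad(m\in T).$$
Induction from the leaves gives $|\lambda|=o(|\lambda|)$. Hence $\lambda=0$, and $u_p=\varepsilon^\varepsilon U$ solves (1.1).

### 4.3. Existence of a critical point

If $r$ is pinned, minimize $J$ on the torus $\mathbb T$.

If $r$ is free, (4.5) and (4.7) give, uniformly on $K\times\mathbb T$,
$$\varepsilon^{-2}\nabla_\xi J=-\tfrac\pi2(q_r^0)^2\nabla\mathcal R+o(1). \tag{4.9}$$
Choose $K$ to contain all maxima of $\mathcal R$ in its interior, and minimize $J$ on $K\times\mathbb T$. Integrating (4.9) at fixed $\theta$ shows that a minimizer satisfies $\mathcal R(\xi)\ge\max\mathcal R-o(1)$. It is therefore an interior critical point.

For a nondegenerate critical point $\xi_0$ of $\mathcal R$, let $K$ be a small square centred at $\xi_0$, with sides along the eigenvectors of the Hessian. If $\xi_0$ is a local maximum or minimum, minimize or maximize $J$ respectively.

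If $\xi_0$ is a saddle, $\nabla J$ points strictly outward on two opposite faces of $K\times\mathbb T$ and strictly inward on the other two. Suppose $J$ has no critical point. A smooth approximation of $\nabla J$ then increases $J$ at a positive rate, so every trajectory leaves through an outward face. The two exit faces split $K\times\mathbb T$ into two disjoint nonempty open sets. This contradicts connectedness.

In each of these cases (4.9) forces $\xi\to\xi_0$. This proves (iii).

### 4.4. Asymptotics and nodal set

Statement (i) follows from Lemma 4 and (3.11), with $b_{v,p}=\varepsilon^\varepsilon(b_v+\varepsilon B_v)$. For (ii), use $\int|\nabla u_p|^2=\int|x|^\alpha|u_p|^{p+1}$, the partition $\chi_v$, and dominated convergence with (3.9).

For (iv), take $\kappa$ small also in terms of $\min|a_v^0|$. On $\Omega_v\cap B_{R_0}$, the function $u_v$ has the sign of $a_v^0$. On the rest of $\Omega_v$,
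$$u_v=a_v^0-P_v^0s+o(1),\qquad s=\varepsilon\log|y|\in[0,l_v^0-\kappa/2].$$
The affine function has a zero in $(0,l_v^0)$ exactly when $a_v^0a_{v^-}^0<0$. For small $\kappa$ this zero lies below $l_v^0-2\kappa$.

Near that value of $s$, the function $\rho_v$ is harmonic. So (2.1) gives $y\cdot\nabla W_v=-P_v^0+o(1)\ne0$. The zero set there is therefore a single closed radial graph $C_v$.

On $\Omega_o$, the difference $U/\varepsilon-q_rG(\cdot,\xi)$ tends to zero uniformly, and in $C^1$ near $\partial\Omega$. By Hopf's lemma, $U$ has no zero in $\Omega_o$. These regions cover $\Omega$, and they are nested according to $T$. ∎

## 5. Proof of Theorem 1

We exhibit nondegenerate balanced trees. At the root, (T3) simply defines $Q_r$, provided $|P_r|>\beta_r$ and $a_rP_r>0$.

### 5.1. Radial vertices and towers

Write $\beta=\beta_v$. For $\vartheta\ge\beta/2$, define
$$|y|^{\alpha_v}e^{\sigma w}=\frac{8\vartheta^2|y|^{2\vartheta-2}}{(1+|y|^{2\vartheta})^2}.$$
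This solves (T1) with $P=\sigma(2\vartheta+\beta)$. If $\vartheta=\beta/2$, it is a leaf. Otherwise it has one child, at $0$, with charge $-\sigma(2\vartheta-\beta)$. For a free child, (T2) holds by radial symmetry.

*This vertex is nondegenerate if $\vartheta\notin\mathbb N$, or if it is a free leaf.* To see this, subtract a translation so that the child, if any, is fixed. Then $\dot w$ is bounded at $0$ and grows at most logarithmically. In $s=\log|y|$, its Fourier modes satisfy
$$\varphi''-n^2\varphi+2\vartheta^2\operatorname{sech}^2(\vartheta s)\,\varphi=0.$$
The solutions bounded at $-\infty$ are the multiples of $e^{ns}(n-\vartheta\tanh\vartheta s)$. The mode $n=0$ is the dilation. For $n\ge1$ the solution grows exponentially unless $n=\vartheta$. For a free leaf, $n=\vartheta=1$ gives the translations.

Now take a path of $m$ radial vertices, all free or all pinned, numbered from the leaf. Give them alternating signs and exponents $\vartheta_j=\beta\tau_j/2$. Then (T3) is exactly (1.2). This gives the towers in (e).

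For (a) we need $\tau_j\notin\mathbb N$ for $j\ge2$. This is known [IS, PR]; here is a short proof. Put $x=\tau_j+1$. Then $y=\tau_{j+1}-1$ is the zero of the increasing function $\log(y/x)-1/x-1/y$. For $y>x$,
$$\frac{2(y-x)}{x+y}<\log\frac yx<\frac{y-x}2\Big(\frac1x+\frac1y\Big).$$
Since $x\ge2$, these bounds show that the function is negative at $y=x+2$ and positive at $y=x+2+\frac3{x(x+2)}$. By induction,
$$0<\tau_{j+1}-\tau_j-4<\frac3{(4j-2)4j}.$$
The right sides sum to $\frac34\log2<1$. So $4j-3<\tau_j<4j-2$ for $j\ge2$, which proves (a).

### 5.2. Clusters

For $a\le1$, let $\nu(a)\ge1$ solve $\nu(1-2\log\nu)=a$. This function is decreasing, with
$$\nu(1)=1,\qquad\nu(0)=\sqrt e,\qquad\nu(-1)=(\tau_2-1)/2.$$
By (T3), a leaf $c$ whose parent has level $a$, with $\sigma_ca<1$, has charge
$$Q_c=2\beta_c\sigma_c\,\nu(\sigma_ca). \tag{5.1}$$

At a vortex vertex, (T2) reads
$$\sum_{c'\ne c}\frac{Q_{c'}}{y_c-y_{c'}}=\frac{\alpha_vQ_c}{4y_c}. \tag{5.2}$$
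Multiplying by $Q_cy_c$ and summing gives
$$\sum_{c<c'}Q_cQ_{c'}=\frac{\alpha_v}4\sum_{c\text{ free}}Q_c^2.$$
Likewise, every solution of the linearized equations satisfies
$$\sum_c\Big(P_v-Q_c-\frac{\alpha_v}2Q_c1_{\{c\text{ free}\}}\Big)\dot Q_c=0. \tag{5.3}$$
By (2.4), all $\dot Q_c$ have the sign of $-\dot a_v$. Hence $\dot a_v=0$ whenever the coefficients in (5.3) have one strict sign. This always holds at a free vertex, since there $P_v^2=\sum Q_c^2$.

Take a vortex root of level $a$ and write $\beta=\beta_r$. Place a positive leaf at $0$, pinned if the root is. Place $k$ free negative leaves at the $k$-th roots of unity. The charges are $Q_0=2\beta\nu(a)$ and $-Q=-4\nu(-a)$.

At the roots of unity, (5.2) becomes $Q_0=(2k-\beta)Q/4$, that is,
$$\frac{\nu(a)}{\nu(-a)}=\frac k\beta-\frac12.$$
This has a solution $a\in(-1,0)$ exactly when $3\beta/2<k<\beta\tau_2/2$. For $\beta=2$ this means $k=4,5$. A free central leaf is balanced by symmetry. Also $P_r=-(2k+\beta)Q/4<-\beta$, so (T3) holds at the root.

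The coefficients in (5.3) are $P_r-Q_0$ and $-(2k-\beta)Q/4$. Both are negative, so $\dot a=0$.

Fix the central point by a translation if it is free. Let $R$ be the monic polynomial whose zeros are the other $k$ points. Their equations say that
$$\mathcal LR:=yR''-(k-1)R'$$
vanishes at the zeros of $R$. This polynomial has degree less than $k$, and it vanishes identically for $R=y^k-1$. The linearized equations therefore give $\mathcal L\dot R=0$ with $\deg\dot R<k$.

Since $\mathcal Ly^j=j(j-k)y^{j-1}$, the polynomial $\dot R$ is constant. This is a rotation and dilation, so the root is nondegenerate. The leaves are nondegenerate by §5.1, provided $\alpha\notin2\mathbb N$ in the pinned case. This proves (b) and the rest of (e).

### 5.3. A bubble with two singular points

We use the following existence theorem [UY]; see also [E].

> Let $\vartheta_1,\vartheta_2,\vartheta_3>0$ be non-integers and $c_j=\cos\pi\vartheta_j$. If $c_1^2+c_2^2+c_3^2+2c_1c_2c_3<1$, then the sphere has a conformal metric of curvature $1$ with cone angles $2\pi\vartheta_j$ at three given points.

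Take $\vartheta_1=\vartheta_2=\vartheta:=\tau_2$ at $\pm1$, and $\vartheta_3=\vartheta_\infty:=\sqrt{2\vartheta^2-1}$ at infinity. The condition becomes
$$(1+\cos\pi\vartheta_\infty)(\cos2\pi\vartheta+\cos\pi\vartheta_\infty)<0.$$
It holds because $10.36<2\vartheta<10.4$ and $7.25<\vartheta_\infty<7.29$. Writing the metric as $\frac12e^w|dy|^2$, we obtain
$$-\Delta w=e^w-4\pi(\vartheta-1)(\delta_1+\delta_{-1}),\qquad w=-2(\vartheta_\infty+1)\log|y|+O(1)\ \text{ at }\infty.$$

Use this as a free positive root, with two negative leaves at $\pm1$. The charges $-2(\tau_2-1)$ agree with (5.1), and $P_r=2(\vartheta_\infty+1)$. So (T1) and (T3) hold.

*Balance.* Use complex derivatives. The Schwarzian $w_{yy}-\frac12w_y^2$ is holomorphic away from $\pm1$. At infinity it is asymptotic to
$$\frac{1-\vartheta_\infty^2}{2y^2}=\frac{1-\vartheta^2}{y^2}.$$
Its principal parts show that it equals
$$\sum_\pm\Big(\frac{1-\vartheta^2}{2(y\mp1)^2}+\frac{c_\pm}{y\mp1}\Big),\qquad c_\pm=-\tfrac12(\vartheta-1)\overline{F_\pm}.$$
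Comparison at infinity gives $c_++c_-=0$ and $c_+-c_-=0$. Thus (T2) holds.

*Nondegeneracy.* Subtract a similarity so that both points are fixed. Then $\varphi=\dot w\in C^2(\mathbb C)$ solves $\Delta\varphi+e^w\varphi=0$, grows at most logarithmically, and satisfies $\nabla\varphi(\pm1)=0$.

The function $\varphi_{yy}-w_y\varphi_y$ is holomorphic away from $\pm1$, bounded near these points, and tends to zero at infinity. So it vanishes. Consequently $V=e^{-w}\varphi_{\bar y}$ is holomorphic on $\mathbb C\setminus\{\pm1\}$, with at most poles at $\pm1$ and $\infty$. The equation for $\varphi$ gives
$$\varphi=-4(V'+w_yV).$$

Suppose $V\not\equiv0$. If $V\sim C(y\mp1)^n$ at $\pm1$, then $\varphi\sim-4C(n+\vartheta-1)(y\mp1)^{n-1}$. Since $\vartheta\notin\mathbb Z$, this forces $n\ge1$. If $V\sim Cy^n$ at infinity, then $\varphi\sim-4C(n-\vartheta_\infty-1)y^{n-1}$, which forces $n\le1$.

So $V$ is a nonzero polynomial of degree at most one with two zeros, which is impossible. Hence $V=0$ and $\varphi=0$. This proves (c).

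For $\alpha=0$, Theorem 3(i)–(ii) now gives bounded-energy Dirichlet solutions whose rescaled potentials $p|u_p|^{p-1}$ converge to this $e^w$. They are counterexamples to the conjecture in [WWWZ, Remark 1.7].

### 5.4. Nodal patterns

Let $T$ be a free nondegenerate balanced tree with all levels nonzero and $q_*:=|Q_r|\ge4\sqrt e$. A single leaf is an example. We build another such tree whose nodal pattern is two copies of that of $T$, side by side.

Change all signs if necessary so that $Q_r=-q_*$; then $a_r<0$. Take a new vortex root of level $a\in(0,1)$. Its children are the roots of two copies of $T$, placed at $\pm1$, and $n$ positive leaves.

By (T3), each copy has charge $-s(a)$, where $se^{-2a/s}=q_*$. In particular $s(a)>q_*$. Each leaf has charge $4\nu(a)$. The ratio $\Gamma(a)=s(a)/(4\nu(a))$ is continuous on $[0,1]$, with $\Gamma(0)\ge1$ and
$$\Gamma(1)-\Gamma(0)\ge\tfrac14q_*(1-e^{-1/2})\ge\sqrt e-1>0.6.$$

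The condition $\sum_{c<c'}Q_cQ_{c'}=0$ holds when
$$\Gamma=\Gamma_n:=n-\sqrt{n(n+1)/2}.$$
This sequence increases from $0$ to infinity in steps smaller than $0.3$. So two consecutive terms lie in $(\Gamma(0),\Gamma(1))$. They cannot both be rational, since $n(n+2)$ is not a square. Choose $n$ and $a$ so that $\Gamma(a)=\Gamma_n$ is irrational.

We place the leaves by Stieltjes' classical method. The operator
$$\mathcal L=(y^2-1)\partial_y^2-4\Gamma y\,\partial_y$$
is triangular on polynomials, with distinct eigenvalues $\mu_j=j(j-1-4\Gamma)$. Let $R$ be its monic eigenpolynomial of degree $n$. A zero of order $j\geq1$ at $\pm1$ would force $j-1=2\Gamma$, so $R(\pm1)\ne0$. The zeros are then simple, by uniqueness for the differential equation. Put the leaves at these zeros.

The equation $\mathcal LR=\mu_nR$ gives (5.2) at the leaves. The identities
$$\sum Q_c\overline{F_c}=0,\qquad\sum Q_cy_c\overline{F_c}=-\sum_{c<c'}Q_cQ_{c'}=0$$
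then give it at $\pm1$. The total charge $P=4\nu(a)(n-2\Gamma)$ is positive, and $P^2=\sum Q_c^2>q_*^2$. So the new root satisfies (T3) and has charge greater than $4\sqrt e$.

For nondegeneracy, (5.3) gives $\dot a=0$. Fix $\pm1$ by a similarity. As in §5.2, we get $(\mathcal L-\mu_n)\dot R=0$ with $\deg\dot R<n$. Hence $\dot R=0$.

By Theorem 3(iv), each copy of the old nodal pattern is enclosed in one new curve, and no other curves appear. After $m$ steps, the nodal domains are nested like the complete binary tree of depth $m$. Every finite forest embeds in such a tree so that ancestry and non-ancestry are both preserved. This proves (d), and completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

For $k=3$, §5.2 gives $a=0$, so the neck at the root has length zero. We therefore attach four leaves directly to $o$. They have signs $\sigma_0=1$ and $\sigma_1=\sigma_2=\sigma_3=-1$, angles $\theta=0$, and positions
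$$x_0=0,\qquad x_j=\varrho e^{2\pi ij/3},\qquad\varrho=e^{-s/\varepsilon}\in[e^{-s_0/\varepsilon},\tfrac12].$$
Here $s_0<\kappa/2$ is small and fixed. The base point consists of four copies of the one-leaf data: $t_v=\frac14$, $A_v=\sqrt e$ and $q_v=4\sigma_vA_v$. We impose (E1) and (E2); there are no equations (E3).

*The reduction.* The mutual distances are at least $\eta^{1/2}$. So on $\Omega_v$, the term of $\Psi$ due to another leaf $v'$ is $-q_{v'}\log|x_v-x_{v'}|+O_*$. Hence Lemma 4 holds uniformly in $\varrho$, with $D$ the derivative in $X$, after two changes. In (3.5), $q_rG(\cdot,\xi)$ becomes $\sum q_vG(\cdot,x_v)$. In (3.4),
$$b_v=q_vt_v+s\sum_{v'\ne v}q_{v'}.$$
The number $b_v$ enters only (E2), so the proof of $C^1$ convergence in Lemma 5 is unchanged.

At $s=0$ the limit system decouples into four one-leaf systems, to which Lemma 6 applies. For small $s_0$, the contraction argument gives a unique solution $X_\varepsilon(\varrho)$, continuous in $\varrho$. It lies within $o(1)$ of the zero of the limit system with parameter $s$.

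That zero has the standard densities and $\lambda=0$. Its depths satisfy $t_1=t_2=t_3$ and, with $\Theta=A_0/A_1=e^{2(t_0-t_1)}$,
$$1=4t_0-12s/\Theta,\qquad1=4t_1+s(8-4\Theta).$$
Thus $\Theta(s)=1+8s+O(s^2)$.

*The remaining equation.* Choose each $Z_v(y)$ to be the same radial function times $y$. Choose the complements of $\mathcal S_v$ compatibly with the dihedral group of the triangle. By uniqueness, $U$ has this symmetry. Hence $\lambda_0=0$, the vector $\lambda_3$ is parallel to the real axis, and $\lambda_1,\lambda_2$ are its rotations. By the formula for $\Lambda_v$ in §4.1, all multipliers vanish once $\Lambda_3(1)=0$.

Test (4.3) with a cutoff of radius comparable to $\varrho$ about $x_3=\varrho$. In the disc, $H(x,x')=\log|1-x\overline{x'}|$. As in (4.5),
$$\frac{\varrho\,\Lambda_3(1)}{2\pi q_3}=\varrho\,\partial_1\Big[q_3H(x,x_3)+\sum_{v\ne3}q_vG(x,x_v)\Big]_{x=x_3}+O_*
=|q_3|\Big(\frac{3\varrho^6}{1-\varrho^6}+1-\Theta(s)+o(1)\Big).$$

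The last bracket is positive at $\varrho=\frac12$, where $s\to0$. It is negative at $s=s_0$, where $\varrho\to0$. So it vanishes at some $\varrho_p$, and there $\varepsilon^\varepsilon U$ solves (1.1).

Since $s=\varepsilon\log(1/\varrho_p)$, every subsequence has a further subsequence along which $s\to0$ or $\varrho_p\to0$. The vanishing of the bracket then forces both. Hence $\varrho_p\to0$, $p^{-1}\log\varrho_p\to0$ and $t_v\to\frac14$. The bubble profiles follow as in §4.4, and $p\int|\nabla u_p|^2\to32\pi e$. ∎

## References

[BIP] L. Battaglia, I. Ianni, A. Pistoia, *New solutions for the Lane–Emden problem in planar domains*, J. Funct. Anal. (2025); arXiv:2407.15742.

[DIP] F. De Marchis, I. Ianni, F. Pacella, *Asymptotic analysis and sign-changing bubble towers for Lane–Emden problems*, J. Eur. Math. Soc. 17 (2015).

[E] A. Eremenko, *Metrics of positive curvature with conic singularities on the sphere*, Proc. Amer. Math. Soc. 132 (2004).

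[EMP] P. Esposito, M. Musso, A. Pistoia, *Concentrating solutions for a planar elliptic problem involving nonlinearities with large exponent*, J. Differential Equations 227 (2006); *On the existence and profile of nodal solutions for a two-dimensional elliptic problem with large exponent in nonlinearity*, Proc. London Math. Soc. 94 (2007).

[GGP] M. Grossi, C. Grumiau, F. Pacella, *Lane Emden problems with large exponents and singular Liouville equations*, J. Math. Pures Appl. 101 (2014).

[GY] F. Gladiali, P. Yang, *New sign-changing solutions to the Hénon problem in dimension 2*, arXiv:2608.15638.

[IS] I. Ianni, A. Saldaña, *Sharp asymptotic behavior of radial solutions of some planar semilinear elliptic problems*, J. Differential Equations 304 (2021).

[K] N. Kapouleas, *Complete constant mean curvature surfaces in Euclidean three-space*, Ann. of Math. 131 (1990).

[PR] A. Pistoia, T. Ricciardi, *New sign-changing solutions for the 2D Lane–Emden problem with large exponents*, arXiv:2312.07164.

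[UY] M. Umehara, K. Yamada, *Metrics of constant curvature 1 with three conical singularities on the 2-sphere*, Illinois J. Math. 44 (2000).

[WWWZ] K. Wang, J. Wei, K. Wu, H. Zhao, *On bubble tree convergence in the two-dimensional Lane–Emden problem*, arXiv:2612.16443.
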